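\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\frz}{\mathfrak f}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\uf}{\mathrm{uf}}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{Freezing operators and theta bases of upper cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every classical or quantum seed of full rank, we prove that the theta functions which are Laurent polynomials form a basis of the upper cluster algebra. We deduce that the freezing operators send every $\Z^I$-pointed basis to a basis, and we give a necessary and sufficient condition for arbitrary pointed bases. Moreover, the theta basis after freezing can always be constructed via localization.
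\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Upper cluster algebras \cite{BFZ} and their quantizations \cite{BZ} include the coordinate rings of many varieties from Lie theory. Freezing a set $F$ of unfrozen vertices in a seed $t$ produces a new seed $\frz_Ft$. Qin's freezing operators compare the upper cluster algebras $\U(t)$ and $\U(\frz_Ft)$, by deleting from a pointed element the terms that involve some $y_j$, $j\in F$. By \cite[Theorem 1.1]{Qin}, they always preserve localized cluster monomials. The corresponding theorems for bases in \cite{Qin} are conditional.

In this paper, we remove the conditions from the theorem on freezing bases. We keep the standing assumption of \cite{Qin} that the $B$-matrix has full rank, and assume nothing else about the seed.

\subsection*{Freezing bases}

Let $I$ be the set of vertices. By \cite[Theorem 1.3]{Qin}, every $\Z^I$-pointed basis is sent to a basis, provided that one such basis is already known to be. This proviso is verified there for injective-reachable seeds, with further hypotheses in the quantum case. It is inherited by the comparison with localization in \cite[Theorem 1.4]{Qin}.

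Let $\vartheta_g$, $g\in\Z^I$, denote the (quantum) theta functions of $t$. They are formal series. Let $\Theta(t)$ be the set of $g$ for which $\vartheta_g$ is a Laurent polynomial, and let $f_j$ denote the unit vectors of $\Z^I$.

\begin{Thm}[Theorems \ref{thm:loc} and \ref{thm:freeze}]\label{intro:freeze}
Let $t$ be any classical or quantum seed of full rank, and $F$ any set of unfrozen vertices.
\begin{enumerate}
\item $\U(t)$ has pointed bases, and each of them has $\Theta(t)$ as its set of degrees.
\item A pointed basis of $\U(t)$ is sent to a basis of $\U(\frz_Ft)$ if and only if $-f_j\in\Theta(t)$ for all $j\in F$. In particular, every $\Z^I$-pointed basis is sent to a basis.
\item We have $\Theta(\frz_Ft)=\Theta(t)+\Z^F$. For $g$ in this set and $e\in\N^F$ large, $x^{-e}\cdot\vartheta_{g+e}=\frz_{F,g}\vartheta_g$. These elements form the theta basis of $\U(\frz_Ft)$.
\end{enumerate}
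\end{Thm}

The condition in (2) can fail, see Example \ref{eg:333}.

\subsection*{Theta bases}

The span of the $\vartheta_g$, $g\in\Theta(t)$, is the middle cluster algebra of \cite{GHKK}. Theorem \ref{intro:freeze} follows from the fact that it is always the whole upper cluster algebra.

\begin{Thm}[Theorem \ref{thm:basis}]\label{intro:theta}
Let $t$ be any classical or quantum seed of full rank. Then $\{\vartheta_g\mid g\in\Theta(t)\}$ is a basis of $\U(t)$. If $\vartheta_g$ appears in the expansion of $z\in\U(t)$, its Newton polytope is contained in that of $z$. The set $\Theta(t)$ does not depend on the quantization, and the quantum upper cluster algebra specializes to the classical one.
\end{Thm}

\begin{Rem}
The equality of the middle and upper algebras was proved under additional hypotheses, such as injective-reachability, in \cite{GHKK}. The skew-symmetric quantum version is in \cite{DM}, and \cite{QinBases} treats general pointed bases for injective-reachable seeds. For such seeds, Fei and Liu \cite{FL} construct the common triangular basis for every quantization and prove the specialization statement.

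Without reachability, Li and Pan \cite{LP} give a polytope basis in the classical case with principal coefficients. Fei \cite{Fei} constructs bases with smallest Newton polytopes for commutative upper Laurent phenomenon algebras over a field, and relates these polytopes to mirror theta functions for a class of smooth varieties. Thus the existence of such bases in the classical case is not new. What we add is that the theta functions always form one, and the quantum case.

Cheung, Magee, Mandel and Muller \cite{CMMM} proved valuative independence. It gives the assertion on Newton polytopes when $z$ is already known to lie in the middle algebra.
\end{Rem}

\begin{Rem}
The main step is to show that the tropicalization of every $z\in\U(t)$ is concave along broken lines (Corollary \ref{cor:concave}). This is a form of the convexity conjectured in \cite[Section 8]{GHKK} and proved there for global monomials. See \cite{ManSurf} for surfaces and \cite{KY} for smooth affine varieties. We prove it by carrying the divisibility conditions that define $\U(t)$ along the attractor flow of \cite{KS14}, using local charts in the spirit of \cite{KS06}. The passage from concavity to Newton polytopes is modelled on the theta reciprocity of \cite{CMMM}. The quantum case also uses a rank two theorem of Gr\"afnitz and Luo \cite{GL}.
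\end{Rem}

\subsection*{Convention}

We take $\kk=\Z$, $v=1$ in the classical case and $\kk=\Z[v^{\pm}]$ in the quantum case. Its fraction field is $K$. Put $[h]=(v^h-v^{-h})/(v-v^{-1})$, which means $h$ when $v=1$. A superscript $\cl$ marks classical objects. The convex hull of the exponents of $z$ is denoted by $\Newt(z)$.

\section{Preliminaries}

\subsection{Seeds}

Fix a seed $t$ with vertices $I$ and unfrozen vertices $I_\uf$. Put $M=\Z^I$. The columns $u_k=p^*e_k\in M$, $k\in I_\uf$, of its $B$-matrix are linearly independent. Denote $L=\bigoplus\Z u_k$ and $L^+=(\bigoplus\N u_k)\setminus\{0\}$. The \emph{order} $|n|$ of $n\in L^+$ is the sum of its coefficients. Primitive vectors are always taken in $L$.

In both cases we fix a compatible form, that is, an integral skew-symmetric form $\lambda$ on $M$ with $\lambda(f_i,u_k)=\delta_{ik}\mathbf d_k$ and $\mathbf d_k>0$. The ring $\kk[M]$ has the commutative product $\cdot$ and the twisted product $x^m*x^{m'}=v^{\lambda(m,m')}x^{m+m'}$. We use the Lie bracket
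\[
\{x^m,x^{m'}\}=[\lambda(m,m')]\,x^{m+m'} .
\]

A series $x^g+\sum_{n\in L^+}c_nx^{g+n}$ is called \emph{$g$-pointed}, and $g$ is its degree. A \emph{pointed basis} consists of pointed elements with distinct degrees. It is $\Z^I$-pointed if all degrees occur. For $F\subset I_\uf$, the linear operator $\frz_{F,g}$ kills $x^{g+n}$ if $n$ involves some $u_j$ with $j\in F$, and fixes it otherwise.

\subsection{Divisibility}

For $0\neq n\in L$, let $d(n)$ be the positive generator of $\lambda(n,M)$. Define
\[
a_n(m)=\lambda(n,m)/d(n),\qquad S_n(m)=m+a_n(m)\,n .
\]
Then $S_n=S_{-n}$ preserves $M$, $L$ and $\lambda$. It acts on series through their exponents. For $a\ge0$, put $E_{n,a}(y)=\prod_{j=1}^a(1+v^{d(n)(2j-a-1)}y)$ and $E_{n,-a}=E_{n,a}^{-1}$. The dilogarithm automorphism is
\[
\Psi_n=\exp\Big\{\sum_{j\ge1}\frac{(-1)^{j-1}x^{jn}}{j\,[jd(n)]},\ -\ \Big\},
\qquad \Psi_n(x^m)=x^m\cdot E_{n,a_n(m)}(x^n).
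\]
Since $E_{n,a}(y)=y^aE_{n,a}(y^{-1})$, we have, as rational functions on each line $m+\Z n$,
\begin{equation}\label{eq:flip}
\Psi_{-n}=S_n\Psi_n^{-1}.
\end{equation}

\begin{Def}
Let $z$ be a formal sum with finitely many terms on each line $m+\Z n$. It is \emph{$n$-divisible} if its part on each line with $a_n(m)>0$ is a Laurent polynomial multiple of $E_{n,a_n(m)}(x^n)$. Equivalently, $\Psi_n^{-1}z$, computed line by line, is again finite on each line.
\end{Def}

The second description shows that $n$-divisible Laurent polynomials are closed under the bracket. A Laurent polynomial is $u_k$-divisible exactly when it is also Laurent in the seed $\mu_kt$. So the starfish theorem \cite[Corollary 1.9]{BFZ}, \cite[Theorem 5.1]{BZ} reads
\begin{equation}\label{eq:starfish}
\U(t)=\{z\in\kk[M]\mid z\text{ is $u_k$-divisible for all }k\in I_\uf\}.
\end{equation}
In particular, the part of $z\in\U(t)$ supported in a coset of $L$ belongs to $\U(t)$.

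\section{A review of scattering diagrams}

\subsection{Walls and theta functions}

We refer to \cite[Sections 1 and 3]{GHKK} and \cite{KS14}. See \cite{ManTheta} for general Lie algebras, which cover the quantum case.

Let $G$ be the group of operators $\exp\{H,-\}$, where $H$ is a series over $K$ supported in $L^+$. We write $\equiv_r$ for congruence modulo terms of order $>r$. A \emph{wall} in the primitive direction $u$ is an operator $\exp\{H,-\}$ with $H$ supported in $\Z_{>0}u$.

Orthogonals are taken with respect to $\lambda$. A point $Q\in M_\R$ is \emph{generic} if its coordinates are linearly independent over $\mathbb Q$. It is \emph{general in $u^\perp$} if $L\cap Q^\perp=\Z u$. For primitive $u\in L^+$ and $Q$ general in $u^\perp$, the cluster scattering diagram gives a wall $\Phi_Q$ in direction $u$, with the following properties.
\begin{itemize}
\item[(D1)] Modulo order $>r$, $\Phi_Q$ depends only on the signs of $\lambda(Q,n)$ for $n\in L^+$ with $|n|\le r$.
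\item[(D2)] Let a path contribute $\Phi_Q^{\pm1}$ when it crosses at $Q$ into the side $\pm\lambda(-,u)>0$. The composite of these contributions depends only on the end points.
\item[(D3)] Fix $r$. For $s\gg0$, we have $\Phi_{Q+su}\equiv_r\Psi_u$ if $u$ is one of the $u_k$, and $\Phi_{Q+su}\equiv_r1$ otherwise.
\end{itemize}

A \emph{broken line} with initial exponent $g$ and generic end point $Q$ is a piecewise linear path $\gamma:(-\infty,0]\to M_\R$ with $\gamma(0)=Q$ and velocities $-m_0=-g,-m_1,\dots,-m_\rho$. It bends at general points of hyperplanes $n_i^\perp$, with $m_i=m_{i-1}+j_in_i$ and $j_i>0$. We require that $x^{m_i}$ appears in the image of $x^{m_{i-1}}$ under the crossing operator. Its weight is the product of the corresponding coefficients.

The theta function $\vartheta_{g,Q}$ is the weighted sum of the final monomials $x^{m_\rho}$. It is $g$-pointed, and a change of $Q$ acts on it by the composite in (D2). Denote $\mathcal C^\pm=\{Q\mid\pm Q_k>0,\ \forall k\in I_\uf\}$, and $\vartheta_g=\vartheta_{g,Q}$ for $Q\in\mathcal C^+$.

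A classical wall in direction $u$ is called \emph{positive} if it has the form
\[
x^m\mapsto x^m\,W(x^u)^{a_u(m)},\qquad W(y)=\prod_{k\ge1}(1+y^k)^{c_k},\quad c_k\in\N .
\]
All $\Phi^\cl_Q$ are positive \cite[Theorem 1.13]{GHKK}. Hence classical broken lines do not cancel each other.

\begin{Rem}
The quantum theta functions have coefficients in $\kk$ and specialize to the classical ones. Indeed, let $G_\kk\subset G$ be the subgroup preserving series over $\kk$. The lowest terms of $H$, for $\exp\{H,-\}\in G_\kk$, are $\kk$-multiples of the $x^n/[d(n)]$. They can be cancelled by products of the elements $\Psi_n^{\pm1}\in G_\kk$, with $x^n$ replaced by various $v^jx^n$. So the order by order construction of the walls stays in $G_\kk$ and commutes with setting $v=1$.
\end{Rem}

\subsection{Joints}

Let $Q$ be general in $u^\perp$, and let $J=Q+su$ be a point that is not general. Every $n\in L\cap J^\perp$ with $\lambda(u,n)=0$ lies in $Q^\perp$, hence in $\Z u$. Therefore $L\cap J^\perp$ spans a plane $\Pi$ on which $\lambda$ is nondegenerate. We call $J$ a \emph{joint}. For $n,n'\in\Pi$, write $n<n'$ if $\lambda(n,n')>0$.

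For primitive $n\in L^+\cap\Pi$, the points $J\pm\epsilon n$ are general in $n^\perp$ for all but countably many $\epsilon$. As $\epsilon\to0^+$, the walls there converge to the \emph{incoming} wall (sign $+$) and the \emph{outgoing} wall (sign $-$). Apply (D2) to a small loop in $J+\Pi$. It shows that the product of the incoming walls in increasing order equals the product of the outgoing walls in decreasing order. Terms of order $r$ are central modulo order $>r$, so we have the following.
\begin{itemize}
\item[(D4)] Modulo order $>r$, the outgoing wall in direction $u$ depends only on the incoming wall in direction $u$ modulo order $>r$, and on the other incoming walls modulo order $>r-1$.
\end{itemize}

More generally, a \emph{list} is a sequence of walls $(\Phi_1,\dots,\Phi_l)$ with directions $n_i\in L\cap\Pi$, such that $n_i<n_j$ for $i<j$. Its \emph{outgoing walls} are the factors in the unique factorization of $\Phi_1\cdots\Phi_l$ in decreasing order. Their directions lie in the cone spanned by $n_1$ and $n_l$, and the two extreme ones are $\Phi_1$ and $\Phi_l$.

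The next lemma is a planar version of \cite[Theorem 1.24]{GHKK}.

\begin{Lem}\label{lem:mutlist}
Assume $l\geq2$ and $\Phi_1=\Psi_{n_1}$, and put $S=S_{n_1}$. The \emph{left mutation} $(S\Phi_2,\dots,S\Phi_l,\Psi_{-n_1})$ has the same outgoing walls as the given list, except that $\Psi_{n_1}$ is replaced by $\Psi_{-n_1}$.
\end{Lem}

\begin{proof}
Let $\mathfrak h$ be the Lie algebra of series supported in $\{m\in L\cap\Pi\mid a_{n_1}(m)>0\}$ with finitely many terms for each value of $a_{n_1}$. Then $Y=\Phi_2\cdots\Phi_l$ lies in $\exp\mathfrak h$. The product of the outgoing walls other than $\Phi_1$ is $Z=\Psi_{n_1}Y\Psi_{n_1}^{-1}$.

Since $E_{n_1,a}$ is a polynomial for $a>0$, the operator $\Psi_{n_1}$ preserves $\mathfrak h$. By \eqref{eq:flip}, it acts there as $\Psi_{-n_1}^{-1}S$. Hence $(SY)\Psi_{-n_1}=\Psi_{-n_1}Z$. The claim follows from the uniqueness of the decreasing factorization in $\exp\mathfrak h$.
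\end{proof}

If $\Phi_l=\Psi_{n_l}$, we have the inverse operation, called the \emph{right mutation}. It gives $(\Psi_{-n_l},S_{n_l}^{-1}\Phi_1,\dots,S_{n_l}^{-1}\Phi_{l-1})$.

Fix a primitive $u$ in the cone spanned by $n_1$ and $n_l$. The \emph{left process} applies left mutations as long as the first direction $w$ satisfies $w<u$. It needs the first wall to be $\Psi_w$ at each step. If it stops, the outgoing wall in direction $u$ is the first wall when $w=u$, and is trivial when $u<w$. The \emph{right process} is defined symmetrically.

\begin{Lem}\label{lem:coxeter}
Assume $\Phi_i=\Psi_{n_i}$ for all $i$. Put $S_i=S_{n_i}$ and $\tau=-S_1\cdots S_l$. If neither process stops, then $\lambda(S_1\cdots S_{i-1}n_i,u)>0$ for all $i$, and $\lambda(u,\tau u)\le0$.
\end{Lem}

\begin{proof}
The first directions in the left process begin with the vectors $S_1\cdots S_{i-1}n_i$, which gives the first claim. After $l$ left mutations, the list has been transformed by $\tau$. So the rays through $\tau^kn_1$ increase, stay before $u$, and converge to a ray $e_+$ fixed by $\tau$. Likewise, the rays through $\tau^{-k}n_l$ decrease to a fixed ray $e_-$, and $u$ lies in the closed cone between $e_+$ and $e_-$.

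The quadratic form $\lambda(w,\tau w)$ vanishes on $e_\pm$ and is positive at $n_1<e_+$. It is therefore nonpositive on that cone.
\end{proof}

\section{Regular functions along walls}

\subsection{Convergent series}

In this section, series are nonzero, have coefficients in $K$, and are supported in one coset of $L$.

Call a rational polyhedral cone $\Gamma\subset L_\R$ \emph{$Q$-positive} if $\lambda(-,Q)>0$ on $\Gamma\setminus\{0\}$. A series $z$ \emph{converges at $Q$} if it is supported in the sum of a polytope and a $Q$-positive cone. In that case, $\lambda(-,Q)$ attains a minimum $\varphi_z(Q)$ on the exponents of $z$. The corresponding terms form a Laurent polynomial $\ini_Qz$.

Let $G_Q$ be the group of operators $\exp\{H,-\}$ with $H$ supported in $\Gamma\setminus\{0\}$ for some $Q$-positive cone $\Gamma$. It acts on the series convergent at $Q$ and preserves $\ini_Q$. Note that $\Psi_n\in G_Q$ if $\lambda(n,Q)>0$.

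\begin{Def}
Let $n$ be primitive and $Q\in n^\perp$. A series $z$ convergent at $Q$ is \emph{$n$-regular at $Q$} if $\alpha z$ is $n$-divisible for some $\alpha\in G_Q$.
\end{Def}

Convergence is an open condition on $Q$, and $n$-regularity is open in $n^\perp$. If $z$ is $n$-regular at $Q$, then $\ini_Qz$ is $n$-divisible.

\begin{Lem}\label{lem:flow}
If $z$ is $n$-regular at $Q$ and converges at $Q-sn$, where $s\ge0$, then it is $n$-regular at $Q-sn$.
\end{Lem}

\begin{proof}
Let $\alpha z$ be $n$-divisible, with $\alpha$ supported in a $Q$-positive cone $\Gamma$. The monomials in $\Gamma$ with $a_n\le0$ and those with $a_n>0$ span complementary Lie subalgebras. Factor $\alpha=\alpha'\alpha''$ accordingly.

A monomial with $a_n\le0$ is $n$-divisible, so bracketing with it preserves $n$-divisibility. Each line receives only finitely many contributions, because $\lambda(-,Q)$ is constant on it. Hence $\alpha''z=\alpha'^{-1}(\alpha z)$ is $n$-divisible.

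On $\Gamma\cap\{a_n\ge0\}$ we have $\lambda(m,Q-sn)=\lambda(m,Q)+s\lambda(n,m)\ge\lambda(m,Q)$. So $\alpha''\in G_{Q-sn}$. The coefficients of $\alpha''z$ are given by the same finite sums at both points. The claim follows.
\end{proof}

\begin{Lem}\label{lem:mutseries}
Let $z$ be $n$-regular at $J$, and put $S=S_n$. There is a series $z'$, $(-n)$-regular at $J$, such that for $Q$ near $J$
\[
z'\in G_Qz\quad\text{if }\lambda(n,Q)<0,\qquad z'\in S(G_Qz)\quad\text{if }\lambda(n,Q)>0 .
\]
The series $S^{-1}z'$ is also $(-n)$-regular at $J$.
\end{Lem}

\begin{proof}
Let $\alpha z$ be $n$-divisible with $\alpha\in G_J$. Define $z'=\Psi_{-n}\alpha z=S\Psi_n^{-1}\alpha z$ line by line. It is finite on each line and $(-n)$-divisible, and so is $S^{-1}z'$.

If $X$ is the support of $\alpha z$, then $z'$ is supported in the convex hull of $X\cup SX$. Since $SJ=J$, both $z'$ and $S^{-1}z'$ converge at $J$. Finally, $\alpha\in G_Q$ for $Q$ near $J$, and $\Psi_{\mp n}\in G_Q$ when $\mp\lambda(n,Q)>0$.
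\end{proof}

For a Laurent polynomial $z$, the function $\varphi_z$ is concave and positively homogeneous, hence superadditive. Its behavior at a bend is as follows.

\begin{Lem}\label{lem:bend}
Let $z$ be a Laurent polynomial such that the exponents of $\ini_Qz$ lie on a line $b+\Z n$. Let a path change its velocity at $Q$ from $-m$ to $-m-jn$, where $j\ge0$. Assume either that $a_n(b)\le0$, or that $\ini_Qz$ is $n$-divisible and $j\le|a_n(m)|$. Then the slope of $\varphi_z$ along the path does not increase at $Q$.
\end{Lem}

\begin{proof}
Write $\Newt(\ini_Qz)=[b,b+\ell n]$. The slope before $Q$ is $-\min\lambda(-,m)$ and the slope after $Q$ is $-\max\lambda(-,m+jn)$, both taken on this segment. So the slope changes by $d(n)\big(j\,a_n(b)-\ell\,|a_n(m)|\big)$. Divisibility gives $\ell\ge a_n(b)$.
\end{proof}

\subsection{Passing through a joint}

Let $z$ converge at a joint $J$ with plane $\Pi$. Let $\phi$ be the restriction of $\varphi_{\ini_Jz}$ to $\Pi$. Then $\varphi_z(J+\epsilon w)=\varphi_z(J)+\epsilon\phi(w)$ for $w\in\Pi$ and small $\epsilon>0$.

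\begin{Prop}\label{prop:joint}
Take a list with directions $n_1,\dots,n_l$ in $\Pi$ such that
\begin{equation}\label{eq:hyp}
\phi(n_i)<0\ \Longrightarrow\ \Phi_i=\Psi_{n_i}\text{ and $z$ is $n_i$-regular at }J .
\end{equation}
Let $u$ be primitive with $\phi(-u)>0$. Then either the outgoing wall in direction $u$ is trivial, or it is $\Psi_u$ and $z$ is $u$-regular at $J-\epsilon u$ for small $\epsilon>0$.
\end{Prop}

\begin{proof}
We may assume that $u$ is in the cone spanned by $n_1$ and $n_l$. Since $\phi(u)\le-\phi(-u)<0$, superadditivity gives $\phi(n_1)<0$ or $\phi(n_l)<0$. Say $\phi(n_1)<0$; the other case is symmetric.

\emph{Step 1: one mutation.} Assume $n_1<u$. Mutate the list on the left, and replace $z$ by the series $z'$ of Lemma \ref{lem:mutseries} for $n=n_1$. Let $\phi'$ be the new function. Then
\[
\phi'(w)=\phi(w)\ \text{ if }\lambda(n_1,w)\le0,\qquad
\phi'(Sw)=\phi(w)\ \text{ if }\lambda(n_1,w)\ge0 .
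\]
Suppose that $i\ge2$ and $z$ is $n_i$-regular at $J$. Then it is so at $J+\epsilon n_i$, and hence $z'$ is $Sn_i$-regular at $J+\epsilon Sn_i$. By Lemma \ref{lem:flow}, $z'$ is $Sn_i$-regular at $J$. It is also $(-n_1)$-regular there. So \eqref{eq:hyp} is preserved.

We have $\phi'(-u)=\phi(-u)$, and $z'\in G_{J-\epsilon u}\,z$. By Lemma \ref{lem:mutlist}, it suffices to prove the proposition for the new data.

If the new first direction $w$ satisfies $w<u$, then $n_1$ is a positive combination of $w$ and $-u$. Since $\phi'(n_1)<0<\phi'(-u)$, we get $\phi'(w)<0$. So the left process can continue. A right mutation is treated in the same way, with $S^{-1}z'$ in place of $z'$.

\emph{Step 2: a process stops.} If the first direction is then $u$, we apply \eqref{eq:hyp} to it, because $\phi(u)<0$. The claim follows from the openness of regularity. If the first direction has passed $u$, the outgoing wall is trivial.

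\emph{Step 3: some process stops.} Suppose that the left process never stops. Each $n_i$ is carried to the first place without changing its value of $\phi$. So $\phi(n_i)<0$ for all $i$, all $\Phi_i=\Psi_{n_i}$, and the right process can be run as well. Suppose that it never stops either.

Put $p_0=u$ and $p_i=S_i^{-1}p_{i-1}=p_{i-1}-a_{n_i}(p_{i-1})n_i$. By Lemma \ref{lem:coxeter},
\[
\lambda(n_i,p_i)=\lambda(n_i,p_{i-1})>0,\qquad \lambda(-u,p_l)=\lambda(\tau u,u)\ge0 .
\]
Consider the path in $\Pi$ which comes from infinity with velocity $p_0$ to the point $n_1$, and which takes the velocity $p_i$ on reaching the ray $\R_{>0}n_i$. By the first inequalities, it reaches all these rays in turn. By the last one, $-u$ lies in the cone spanned by $n_l$ and $p_l$. So the final segment meets the ray $\R_{>0}(-u)$ or runs in its direction. In either case, $\phi$ takes positive values on that segment.

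On the other hand, $\phi$ is concave along the path by \eqref{eq:hyp} and Lemma \ref{lem:bend}. Its initial slope is $-\phi(-u)<0$, and $\phi(n_1)<0$. So it stays negative after $n_1$. This is a contradiction.
\end{proof}

\subsection{Concavity along broken lines}

Let $z\in\U(t)$ be supported in one coset of $L$. For $Q$ general in $u^\perp$, the exponents of $\ini_Qz$ lie on a line $b+\Z u$. Put $h(Q)=a_u(b)$.

\begin{Thm}\label{thm:walls}
If $h(Q)>0$, then either $\Phi_Q=1$, or $\Phi_Q=\Psi_u$ and $z$ is $u$-regular at $Q$.
\end{Thm}

\begin{proof}
We prove the statement with $\equiv_r$ in place of equality, for all $u$ and $Q$, by induction on $r$. The case $r=0$ is trivial.

Consider the half-line $Q+su$, $s\ge0$. The derivative of the concave function $\varphi_z(Q+su)$ is $-d(u)h(Q+su)$. So $h>0$ at all its general points. For $s\gg0$, the statement holds by (D3) and \eqref{eq:starfish}.

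Now let $s$ decrease. The half-line contains finitely many joints lying on some $n^\perp$ with $n\in L^+\setminus\Z u$ and $|n|\le r$. Between them, the statement persists by (D1) and Lemma \ref{lem:flow}.

Let $J$ be one of these joints. For small $\epsilon$ we have
\[
\phi(-u)=d(u)\,h(J-\epsilon u)>0,\qquad \phi(n)=-d(n)\,h(J+\epsilon n).
\]
Form the list of the incoming walls with $|n|\le r$. For each direction $n$ with $\phi(n)<0$, the statement is known at $J+\epsilon n$: to order $r$ if $n=u$, and to order $r-1$ otherwise. Accordingly, delete this wall or replace it by $\Psi_n$. In the latter case, $z$ is $n$-regular at $J$ by Lemma \ref{lem:flow}.

By (D4), these changes do not affect the outgoing wall in direction $u$ modulo order $>r$. Proposition \ref{prop:joint} now gives the statement at $J-\epsilon u$. After finitely many steps we reach $Q$.
\end{proof}

\begin{Cor}\label{cor:concave}
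Let $0\ne z\in\U(t)$, classical or quantum, be supported in one coset of $L$. Then $\varphi_z$ is concave along every classical broken line.
\end{Cor}

\begin{proof}
Consider a bend at $Q\in u^\perp$ from $m$ to $m+ju$. Then $\Phi_Q^\cl\neq1$, hence $\Phi_Q\ne1$. If $h(Q)>0$, Theorem \ref{thm:walls} shows that $\ini_Qz$ is $u$-divisible and that $\Phi^\cl_Q$ is the classical $\Psi_u$. So $j\le|a_u(m)|$. Thus Lemma \ref{lem:bend} applies at every bend.
\end{proof}

\section{Theta bases}

\subsection{Newton polytopes of classical theta functions}

\begin{Lem}\label{lem:move}
Let $Q$ and $Q'\in\mathcal C^\pm$ be generic. Suppose that $x^m$ appears in one of $\vartheta_{g,Q}$ and $\vartheta_{g,Q'}$. Then the other contains some $x^{m'}$ with $m-m'\in L^+\cup\{0\}$ and $\pm\lambda(m',Q)\le\pm\lambda(m,Q)$.
\end{Lem}

\begin{proof}
A hyperplane $n^\perp$, $n\in L^+$, separates $Q$ from $Q'$ only if $\pm\lambda(n,Q)>0$. So the operator relating the two series, and its inverse, shift exponents only by sums of such $n$.
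\end{proof}

\begin{Prop}\label{prop:newton}
Let $0\ne z\in\U(t)$ be supported in one coset of $L$. Take a generic $Q_-\in\mathcal C^-$, and let $g$ be the exponent of $z$ that minimizes $\lambda(-,Q_-)$. Then all exponents of $\vartheta_g^\cl$ lie in $\Newt(z)$.
\end{Prop}

Note that if $z$ is pointed, then $g$ is its degree.

\begin{proof}
Denote $\varphi=\varphi_z$. Every linear function on $L_\R$ has the form $\lambda(-,w)$. So if the claim fails, some exponent $m$ of $\vartheta^\cl_g$ satisfies
\begin{equation}\label{eq:violate}
\lambda(m,w)<\varphi(w)
\end{equation}
for some generic $w$. By Lemma \ref{lem:move}, we may instead take $m$ to be an exponent of $\vartheta^\cl_{g,w}$. Let $\gamma$ be a classical broken line ending at $w$ with exponents $m_0=g,\dots,m_\rho=m$, where $m_i=m_{i-1}+j_in_i$. We have $\rho\geq1$, since $g$ is an exponent of $z$.

\emph{Step 1: reversing $\gamma$.} Move $w$ slightly to a rational point, keeping the exponents $m_i$ and the inequality \eqref{eq:violate}. The bending times $s_1<\dots<s_\rho<0$ become rational. Write $\gamma(s)=p_i-sm_i$ on the $i$-th segment, so that $p_\rho=w$. Since $\gamma$ is continuous and $\gamma(s_i)\in n_i^\perp$,
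\[
p_{i-1}=p_i+|s_i|\,j_in_i,\qquad |a_{n_i}(p_i)|=|s_i|\,|a_{n_i}(m_{i-1})| .
\]
Moreover, $\lambda(m_i,p_i)=\lambda(m_i,\gamma(s))$ does not change at the bends. Hence
\begin{equation}\label{eq:momentum}
\lambda(g,p_0)=\lambda(m,w)<\varphi(w).
\end{equation}

The path $s\mapsto|s|\,\gamma(1/s)$ is given by $m_i-sp_i$ on its successive segments. It has exponents $p_\rho,\dots,p_0$, it bends on the same rays as $\gamma$, and it ends at $g$. Choose $N>0$ such that all $Np_i$ and $N|s_i|$ are integral. Rescale the time so that the exponents become $Np_i$, and move the end point to any generic $Q$ near $g$.

We claim that the result is a classical broken line. Let $W$ be the wall function at its bend on $n_i^\perp$. This bend is close to the ray through the original bend of $\gamma$. By (D1), $y^{j_i}$ appears in $W^{|a_{n_i}(m_{i-1})|}$. By positivity, $y^{N|s_i|j_i}$ appears in the $N|s_i|$-th power of this series, which is $W^{|a_{n_i}(Np_i)|}$. This proves the claim. So $x^{Np_0}$ appears in $\vartheta^\cl_{Nw,Q}$ for all generic $Q$ near $g$.

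\emph{Step 2: moving to $\mathcal C^-$.} By Lemma \ref{lem:move}, $\vartheta^\cl_{Nw,Q_-}$ has an exponent $p$ with $\lambda(Q,p)\le\lambda(Q,Np_0)$. Both $p-Nw$ and $Np_0-p$ lie in $L^+\cup\{0\}$, so $p$ ranges over a finite set. Letting $Q$ tend to $g$ and using \eqref{eq:momentum}, we find such an exponent with
\[
\lambda(g,p)<N\varphi(w).
\]

Take a classical broken line ending at $Q_-$ with initial exponent $Nw$ and final exponent $p$. Along it, $\varphi$ has initial slope $-N\varphi(w)$. Its final slope is $-\lambda(g,p)$, because $\varphi=\lambda(g,-)$ near $Q_-$. So the slope has increased, contradicting Corollary \ref{cor:concave}.
\end{proof}

\subsection{Quantum walls}

When the principal part of the $B$-matrix is skew-symmetric, quantum and classical theta functions have the same exponents \cite{DM}. In general, quantum positivity fails, and we compare the walls instead. Call a positive wall \emph{infinite} if infinitely many of its $c_k$ are nonzero. Call a quantum wall infinite if its specialization is positive and infinite.

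We use the following \emph{sorting} procedure, cf.\ \cite[Appendix C.3]{GHKK} and \cite{Nak}. Fix $r$ and a finite product of walls with directions in $L^+\cap\Pi$. Whenever two adjacent factors are in increasing order, replace them by their outgoing walls, and discard the factors $\equiv_r1$. Two factors are exchanged at most once, and the lowest order of each new factor is at least the sum of theirs. So the procedure terminates, and it gives the decreasing factorization modulo order $>r$.

The outgoing walls of two positive walls are positive, and this remains true with formal parameters attached to the factors $1+y^k$ \cite[Proposition C.13]{GHKK}. Attach a parameter $\xi$ to some factors, sort, and compare $\xi=0$ with $\xi=1$. We obtain the following monotonicity.
\begin{itemize}
\item[(M)] The decreasing factorization of a product of positive walls consists of positive walls. Their exponents $c_k$ do not increase when factors $1+y^k$ are removed from the product.
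\end{itemize}
In particular, the exponents $c_k$ of $\Phi^\cl_{Q+su}$ are nonincreasing in $s$.

We also need a known result in rank two. Consider the two classical walls $Y\mapsto Y(1+X)^\mu$ and $X\mapsto X(1+Y)^{-\nu}$, where $\mu,\nu\ge1$. If $a,b>0$ and
\begin{equation}\label{eq:dense}
\nu a^2+\mu b^2\le\mu\nu ab,
\end{equation}
then the outgoing wall in the direction of $X^aY^b$ is infinite. When the inequality is strict, this follows from \cite[Theorem 1(a)]{GL}, which gives a nontrivial factor for every multiple of $(a,b)$. Equality forces $\mu\nu=4$. Then the wall function is a positive power of $(1-y)^{-2}$ or of $(1+y)(1-y)^{-2}$, see \cite{Rea}.

\begin{Lem}\label{lem:two}
Let $(\Phi_1,\Phi_2)$ be a list of quantum walls in which each $\Phi_i$ is $\Psi_{n_i}$ or infinite. Then the outgoing wall in any direction $u$ is trivial, equal to $\Psi_u$, or infinite.
\end{Lem}

\begin{proof}
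We may assume $u=\alpha n_1+\beta n_2$ with $\alpha,\beta>0$. Put $\kappa=\lambda(n_1,n_2)$ and $d_i=d(n_i)$. Suppose that $\Phi_i^\cl$ has a factor $1+y^{k_i}$ for $i=1,2$. Apply \eqref{eq:dense} to $X=x^{k_1n_1}$ and $Y=x^{k_2n_2}$, for which $\mu=k_2\kappa/d_1$ and $\nu=k_1\kappa/d_2$. By (M), the outgoing wall is infinite if
\begin{equation}\label{eq:dense2}
d_1\alpha^2/k_1+d_2\beta^2/k_2\le\kappa\alpha\beta .
\end{equation}
If both walls are infinite, this holds for large $k_1$ and $k_2$.

If $\Phi_1$ is infinite and $\Phi_2=\Psi_{n_2}$, it holds for large $k_1$ whenever $d_2\beta<\kappa\alpha$, that is, $u<S_{n_2}^{-1}n_1$. For the remaining $u$, one right mutation shows that the outgoing wall is $S_{n_2}^{-1}\Phi_1$ or trivial. The opposite case is symmetric.

Finally, let $\Phi_i=\Psi_{n_i}$ for both $i$. If a process stops, the outgoing wall is $1$ or $\Psi_u$. Otherwise, Lemma \ref{lem:coxeter} gives
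\[
0\ge\lambda(u,\tau u)=\frac{\kappa^2}{d_1d_2}\big(d_1\alpha^2+d_2\beta^2-\kappa\alpha\beta\big),
\]
which is \eqref{eq:dense2} with $k_1=k_2=1$.
\end{proof}

\begin{Prop}\label{prop:qwalls}
Every quantum wall $\Phi_Q$ is either infinite or equal to $\Psi_u^c$ for some $c\in\N$.
\end{Prop}

\begin{proof}
Assume that $\Phi_Q$ is not infinite. By (M), neither is any $\Phi_{Q+su}$ with $s\ge0$. We show that $\Phi_Q\equiv_r\Psi_u^c$ for some $c\in\N$ by induction on $r$. We follow the half-line as in the proof of Theorem \ref{thm:walls}. By (D1) and (D3), only the passage through a joint $J$ needs an argument.

Take the incoming walls with $|n|\le r$, and keep the infinite ones. If an incoming wall is not infinite, neither are the walls at $J+\epsilon n$, by (M). So it is congruent to some $\Psi_n^c$, to order $r$ if $n=u$ and to order $r-1$ otherwise. Replace it by $c$ factors $\Psi_n$, taking $c=0$ if $|n|$ exceeds that order. At the classical level, this only removes factors. By (D4), it does not change the outgoing wall in direction $u$ modulo order $>r$.

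Now sort the product. By Lemma \ref{lem:two}, every factor that occurs is of the form $\Psi_n$ or is infinite. By (M), discarding factors does not increase the exponents of the classical decreasing factorization. So an infinite factor in direction $u$ would make the outgoing wall at $J$ infinite, and then $\Phi_Q$ too. Hence all factors in direction $u$ are $\Psi_u$.
\end{proof}

\begin{Cor}\label{cor:qtheta}
Every exponent of $\vartheta_{g,Q}$ lies in the convex hull of the exponents of $\vartheta^\cl_{g,Q}$. If $\vartheta_g^\cl$ is a Laurent polynomial, then $\vartheta_g\in\U(t)$.
\end{Cor}

\begin{proof}
Take a quantum broken line with final exponent $m$. Consider a bend by $jn$, and let $a\ge1$ be the value of $|a_n|$ on the adjacent exponents. If the wall is $\Psi_n^c$, then $j\le ca$, so $y^{Nj}$ appears in $(1+y)^{Nca}$ for every $N$. If the wall is infinite, its specialization has a factor $1+y^k$ with $k\ge j$. Then $y^{Nj}$ appears in $(1+y^k)^{Na}$ whenever $k$ divides $N$.

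So for a suitable $N$, the same path with all exponents multiplied by $N$ is a classical broken line. Thus $x^{Nm}$ appears in $\vartheta^\cl_{Ng,Q}$. The difference $(\vartheta^\cl_{g,Q})^N-\vartheta^\cl_{Ng,Q}$ is a nonnegative combination of theta functions \cite[Proposition 6.4]{GHKK}. The first claim follows.

For $k\in I_\uf$, the classical diagram has a chamber separated from $\mathcal C^+$ by the single wall $\Psi_{u_k}$. By Proposition \ref{prop:qwalls}, so does the quantum diagram. Take a generic $Q$ in it. If $\vartheta^\cl_g$ is a Laurent polynomial, then so is $\vartheta^\cl_{g,Q}$ \cite[Proposition 7.1]{GHKK}. By the first claim, $\vartheta_g$ and $\Psi_{u_k}^{-1}\vartheta_g=\vartheta_{g,Q}$ are Laurent polynomials. Now apply \eqref{eq:starfish}.
\end{proof}

\subsection{The basis theorem}

\begin{Thm}\label{thm:basis}
The set $\Theta(t)$ is the same in the classical and quantum cases, and $\{\vartheta_g\mid g\in\Theta(t)\}$ is a $\kk$-basis of $\U(t)$. If $z=\sum c_g\vartheta_g\in\U(t)$, then $\Newt(\vartheta_g)\subset\Newt(z)$ whenever $c_g\neq0$. Setting $v=1$ identifies $\U(t)/(v-1)\U(t)$ with $\U^\cl(t)$.
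\end{Thm}

\begin{proof}
By Corollary \ref{cor:qtheta} and specialization, the two sets $\Theta(t)$ agree, and the corresponding theta functions belong to $\U(t)$. They are linearly independent, being pointed with distinct degrees.

Let $0\neq z\in\U(t)$. We may assume that it is supported in one coset of $L$. Choose $g$ as in Proposition \ref{prop:newton}, and let $c_g$ be the coefficient of $x^g$ in $z$. That proposition and Corollary \ref{cor:qtheta} show that $g\in\Theta(t)$ and $\Newt(\vartheta_g)\subset\Newt(z)$.

Then $z-c_g\vartheta_g\in\U(t)$ is supported in $\Newt(z)\setminus\{g\}$. As $g$ is a vertex, the new Newton polytope has fewer lattice points. We conclude by induction. The last claim holds because specialization sends the basis to the basis.
\end{proof}

\section{Constructing bases after freezing}

Fix $F\subset I_\uf$. Let $t'=\frz_Ft$ be the seed with $F$ frozen and with the same form $\lambda$. Denote its theta functions by $\vartheta'_g$. We have
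\begin{equation}\label{eq:freezetheta}
\frz_{F,g}\vartheta_g=\vartheta'_g,\qquad \vartheta'_{g+e}=x^e\cdot\vartheta'_g\quad(g\in M,\ e\in\Z^F).
\end{equation}
The first identity is \cite[Theorem 5.2]{Qin}, and its proof applies to any quantization. Indeed, killing the $x^n$ that involve $F$ is a Lie algebra homomorphism which takes the scattering diagram of $t$ to that of $t'$. The broken lines that survive are those of $t'$. The second identity holds because $\lambda(e,u_k)=0$ for $k\in I_\uf\setminus F$.

\subsection{Localization}

\begin{Thm}\label{thm:loc}
Let $g\in\Theta(t')$ and $e\in\Z^F$. Then $\vartheta_{g+e}=x^e\cdot\vartheta'_g$ if and only if $x^e\cdot\vartheta_g'\in\U(t)$. This holds whenever all coordinates $e_j$, $j\in F$, are large enough. Consequently, $\Theta(t')=\Theta(t)+\Z^F$, and the localized functions $x^{-e}\cdot\vartheta_{g+e}$ form the theta basis of $\U(t')$.
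\end{Thm}

\begin{proof}
Put $z=x^e\cdot\vartheta'_g\in\U(t')$. If $z=\vartheta_{g+e}$, then $z\in\U(t)$ by Theorem \ref{thm:basis}.

Conversely, let $z\in\U(t)$. It is $(g+e)$-pointed. By Proposition \ref{prop:newton} and Corollary \ref{cor:qtheta}, $\vartheta_{g+e}$ is supported in $\Newt(z)$. So none of its terms involves $F$, and \eqref{eq:freezetheta} gives $\vartheta_{g+e}=\frz_{F,g+e}\vartheta_{g+e}=z$.

For large $e$, all exponents of $z$ have nonnegative coordinates in $F$. Then $z$ is $u_j$-divisible for $j\in F$, so $z\in\U(t)$ by \eqref{eq:starfish}. This proves $\Theta(t')\subset\Theta(t)+\Z^F$. The reverse inclusion follows from \eqref{eq:freezetheta}. The last claim is Theorem \ref{thm:basis} for $t'$.
\end{proof}

The first assertion was known when $x^e\cdot\vartheta'_g$ is a finite combination of theta functions of $t$, by the extension theorem of \cite{CMMM}.

\subsection{Freezing}

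\begin{Thm}\label{thm:freeze}
Every pointed basis $\mathcal S=\{s_g\}$ of $\U(t)$ has $\Theta(t)$ as its set of degrees. The elements $\frz_{F,g}s_g$ form a basis of the submodule $\bigoplus_{g\in\Theta(t)}\kk\vartheta'_g$ of $\U(t')$. They form a basis of $\U(t')$ if and only if $-f_j\in\Theta(t)$ for all $j\in F$. In particular, they do so whenever $\mathcal S$ is $\Z^I$-pointed.
\end{Thm}

\begin{proof}
We compare $\mathcal S$ with the theta basis by the triangularity argument of \cite[Section 6]{Qin}. Suppose that a $g$-pointed element is a finite combination of pointed elements $b_m$ with distinct degrees $m$. Looking at the maximal degrees in the dominance order, we see that $b_g$ appears with coefficient $1$, and that the other degrees lie in $g+L^+$. Moreover, $\frz_{F,g}b_m$ is either $0$ or $\frz_{F,m}b_m$.

By Theorem \ref{thm:basis}, this applies to the expansion of each $s_g$ in theta functions. It also applies to the expansion of each $\vartheta_g$, $g\in\Theta(t)$, in $\mathcal S$. So the two bases have the same degrees, and their images have the same span. The images are linearly independent because they are pointed. With \eqref{eq:freezetheta}, this proves the first two claims.

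By Theorem \ref{thm:basis} for $t'$ and Theorem \ref{thm:loc}, the span is $\U(t')$ if and only if $\Theta(t)=\Theta(t)+\Z^F$. Now $\Theta(t)$ is the set of degrees of the pointed elements of $\U(t)$. So it is a monoid containing all $f_j$. The equality therefore holds if and only if $-f_j\in\Theta(t)$ for all $j\in F$.
\end{proof}

\begin{Eg}\label{eg:333}
Let $I_\uf=\{1,2,3\}$ and $b_{12}=b_{23}=b_{31}=3$, with skew-symmetric principal part and principal coefficients. The function $\sigma(m)=m_1+m_2+m_3$ vanishes on $L$. Suppose that $0\neq z\in\U(t)$ is supported in a coset on which $\sigma<0$.

Let $H>0$ be the largest value of $-m_k$ over all exponents $m$ of $z$ and all $k\le3$. Say it is attained for $k=1$. By $u_1$-divisibility, $z$ has two exponents whose second coordinates differ by at least $3H$. But these coordinates lie in the interval $[-H,\sigma+2H]$, whose length is less than $3H$. This is impossible.

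Hence $-f_j\notin\Theta(t)$ for $j=1,2,3$. For this seed and any nonempty $F$, no pointed basis is sent to a basis by freezing. Localization still produces a basis of $\U(\frz_Ft)$, by Theorem \ref{thm:loc}.
\end{Eg}

\end{document}
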